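\documentclass{article}
\usepackage{amsfonts,amsmath}

\def\S{\mathbb{S}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Re{\mathop{\rm Re}}
\def\tr{\mathop{\rm tr}}

\begin{document}
\title{A Non-Quadratic Homogeneous Solution of a Fully Nonlinear
Elliptic Equation in Four Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\em Abstract.} We construct a non-quadratic homogeneous order 2
solution, real analytic off the origin, of a smooth uniformly elliptic
equation $F(D^2u)=0$ in $\R^4$. This disproves the main theorem of
Nadirashvili and Vl\u adu\c t, arXiv:1201.1022.

\section{Introduction}

This note concerns the equation
\begin{equation}\label{eq}
F(D^2u)=0,
\end{equation}
where $F$ is a smooth function on the space $S^2(\R^n)$ of symmetric
matrices. The equation is uniformly elliptic if, for some constant $C$,
\begin{equation}\label{ell}
C^{-1}I\le DF(X)\le CI\qquad\mbox{for all } X\in S^2(\R^n).
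\end{equation}

Viscosity solutions of (\ref{eq}) are locally $C^{1,\varepsilon}$, see
[CC], but they need not be $C^2$. Nadirashvili and Vl\u adu\c t [NV1]
found the first non-classical solution, in dimension 12, and together
with Tkachev [NTV] they found one in dimension 5. Both are homogeneous
of order 2 and real analytic off the origin. In dimension 3 every
solution of this kind is a quadratic form, by a theorem of Alexandrov
[A]. Han, Nadirashvili and Yuan [HNY] extended this to smooth solutions.

For dimension 4, Theorem 1 of [NV2] asserts that a homogeneous order 2
real analytic solution of (\ref{eq}), (\ref{ell}) in
$\R^4\setminus\{0\}$ is a quadratic polynomial. Our aim was to give a
simpler proof of that assertion. {\em We give no such proof, because
the assertion is false.}

\medskip
{\bf Theorem 1.} {\it There are a polynomial $p$ on $\R^4$ and a smooth
function $F$ on $S^2(\R^4)$ satisfying $(\ref{ell})$ such that
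$$u(x)=|x|^2\,p(x/|x|)$$
solves $F(D^2u)=0$ in $\R^4\setminus\{0\}$, and $D^2u$ is injective on
$\S^3$. In particular, $u$ is homogeneous of order $2$, real analytic in
$\R^4\setminus\{0\}$, and not a quadratic polynomial.}

\medskip
The least dimension in which such solutions exist is therefore 4 and not
5. The Remark at the end of the paper identifies a step of [NV2] that
fails.

By a criterion of [NV1], it suffices to find a function whose Hessians
have uniformly indefinite differences. We start from a torus-invariant
function $U$ for which this fails only on two circles and at antipodal
pairs of points. Near the circles we insert rescaled copies of the
explicit function
$$v(z,w)=\frac9{16}\,\frac{(|z|^2+|w|^2)^{4/3}}{|z|^{2/3}}
+\frac{\Re(\bar zw^2)}{|z|},\qquad (z,w)\in\C^2,\ z\ne0,$$
whose second term contains the cubic of Lawson [L]. We then join the odd
parts of the two copies so as to separate antipodal points.

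The closest earlier work is that of Kim [K], who recently constructed
non-classical solutions in $\R^4$. He too starts from a homogeneous
function for which the criterion fails along finitely many circles,
rescales across these circles, averages the Hessian using the complex
structure, and concludes by compactness. He quotes [NV2] as an
obstruction to homogeneity of order 2, and avoids it by adding a term
containing $\log|x|$. The new ingredients here are Lemmas 2 and 4, which
allow us to keep the homogeneity.

Section 2 contains the criterion and the three pieces of the
construction. They are assembled in Section 3.

\section{Preliminary results}

We identify symmetric matrices with quadratic forms. A form is
{\it indefinite} if it takes both signs. Otherwise it is
{\it semidefinite}; this is a closed condition, and it includes the zero
form. A subscript $e$ denotes the derivative along a constant vector $e$.

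Let $u$ be homogeneous of order 2 and smooth near a cone
$K\subset\R^4\setminus\{0\}$. We call $u$ {\it hyperbolic on $K$} if

\smallskip
(a) $D^2u_e(x)$ is indefinite for all $x\in K$ and $e\notin\R x$;

\smallskip
(b) $D^2u(x)-D^2u(y)$ is indefinite whenever $x,y\in K$ lie on different
rays.

\smallskip\noindent
If $K=\R^4\setminus\{0\}$ we simply call $u$ {\it hyperbolic}. Since
$D^2u$ is constant on rays, it suffices to check (a) for unit vectors
$e\perp x$. Both conditions are preserved if we multiply $u$ by a
positive constant, add a quadratic form, or make an invertible linear
change of variables.

If $u_k\to u$ in $C^3$ near $x$ and $x_k,y_k\to x$, then integration
along a segment gives
\begin{equation}\label{diff}
D^2u_k(x_k)-D^2u_k(y_k)=D^2u_{e_k}(x)+o(|e_k|),\qquad e_k=x_k-y_k .
\end{equation}
If moreover $x_k\neq y_k$ lie on $\S^3$, then every limit of $e_k/|e_k|$
is a unit vector orthogonal to $x$.

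\medskip
{\bf Lemma 0.} {\it If a hyperbolic function exists, then there is one
of the form $|x|^2p(x/|x|)$ with $p$ a polynomial.}

\medskip
{\em Proof.} Let $u$ be hyperbolic. Take polynomials $p_k\to u$ in
$C^3(\S^3)$ and put $u_k=|x|^2p_k(x/|x|)$. By compactness, $u_k$
satisfies (a) for large $k$. Suppose that, along a subsequence, (b) fails
for $u_k$ at points $x_k\ne y_k$ of $\S^3$ converging to $x,y$. If
$x\ne y$, this contradicts (b) for $u$. If $x=y$, then by (\ref{diff}) it
contradicts (a) for $u$. The lemma is proved.

\medskip
The next lemma is a form of the Main Lemma of [NV1]; see also
[K, Proposition 2.1]. We include a proof, which follows the same plan.

\medskip
{\bf Lemma 1.} {\it A hyperbolic function $u$ solves $(\ref{eq})$ in
$\R^4\setminus\{0\}$ for some smooth $F$ satisfying $(\ref{ell})$.}

\medskip
{\em Proof.} By (a) and (b), the map $D^2u$ embeds $\S^3$ onto a compact
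submanifold $\Sigma\subset S^2(\R^4)$. By (a), (b) and (\ref{diff}), the
quotients $(D^2u(x)-D^2u(y))/|x-y|$, for $x\neq y$ in $\S^3$, lie in a
compact set of indefinite matrices. Hence for large $\Lambda$ the Pucci
operator
$$\mathcal P(X)=\max\{\tr(AX): I\le A\le\Lambda I\}$$
satisfies $\mathcal P(X-Y)\ge0$ for all $X,Y\in\Sigma$. The Lipschitz
function
$$F_0(X)=\min_{Y\in\Sigma}\mathcal P(X-Y)$$
therefore vanishes on $\Sigma$. It also satisfies
$\tr N\le F_0(X+N)-F_0(X)\le\Lambda\tr N$ for $N\ge0$. It remains to
smooth $F_0$ while keeping it zero on $\Sigma$.

By (a), a tangent space $T_Y\Sigma$ contains no nonzero semidefinite
matrix. By separation of convex sets, the normal space at $Y$ then
contains a positive definite matrix. A partition of unity gives a smooth
positive definite normal field $\nu$ on $\Sigma$. Let $d$ be the distance
to $\Sigma$ and $\pi$ the nearest point projection, and put
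$$F_1(X)=\tr\big(\nu(\pi X)(X-\pi X)\big).$$
On $\Sigma$ we have $F_1=0$ and $DF_1=\nu$. So in a small tube $\{d<r\}$
the function $F_1$ is smooth, $cI\le DF_1\le c^{-1}I$ with $0<c<1$, and
$|F_1-F_0|\le C_1d$.

Since $\int_0^r d\rho/\rho=\infty$, there is a smooth function
$0\le\kappa\le1$ of $d$, equal to 1 near $\Sigma$ and compactly supported
in the tube, such that $(C_1+1)\,d\,|D\kappa|\le c/2$. Let $F_2$ be a
mollification of $F_0$ so fine that $|F_2-F_0|\le d$ on the support of
$D\kappa$. We have $I\le DF_2\le\Lambda I$. The function
$F=\kappa F_1+(1-\kappa)F_2$ is smooth and vanishes on $\Sigma$, and
$$DF=\kappa DF_1+(1-\kappa)DF_2+(F_1-F_2)D\kappa .$$
The last term has norm at most $c/2$, so (\ref{ell}) holds. The lemma is
proved.

\medskip
From now on $\R^4=\C^2$. Points are written $x=(z,w)$, the argument of a
quadratic form is written $(\xi,\eta)$, and
$$z=se^{i\varphi},\quad w=te^{i\theta},\quad \tau=t/s\in[0,\infty],
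\quad a=e^{-i\varphi},\quad b=e^{-i\theta}.$$
For a function $U=s^2G(\tau)$ put
$$A=2G-\tau G',\qquad B=G'/\tau,\qquad P=G''-G'/\tau .$$
Then $U_s/s=A$, $U_t/t=B$, $U_{ss}=A+\tau^2P$, $U_{st}=-\tau P$ and
$U_{tt}=B+P$. Thus for $0<\tau<\infty$
\begin{equation}\label{hess}
D^2U=A|\xi|^2+B|\eta|^2+P\,\ell^2,\qquad \ell=\Re(b\eta-\tau a\xi),
\end{equation}
\begin{equation}\label{AB}
A'=-\tau P,\qquad B'=P/\tau .
\end{equation}

\medskip
{\bf Lemma 2.} {\it The function
$$v=\tfrac9{16}\,s^{-2/3}(s^2+t^2)^{4/3}+t^2\cos(2\theta-\varphi)$$
is hyperbolic on $\{z\ne0\}$.}

\medskip
{\em Proof.} Put $q=1+\tau^2$ and $\psi=2\theta-\varphi$. Then
$v=s^2G(\tau)+\Re(aw^2)$ with $G=\frac9{16}q^{4/3}$, so $v$ is smooth for
$z\neq0$. For this $G$,
$$A=\tfrac32q^{1/3}-\tfrac38q^{4/3},\qquad B=\tfrac32q^{1/3},\qquad
P=\tau^2q^{-2/3}.$$
We use complex derivatives. From (\ref{hess}) and the formulas
$\partial_za=-a^2/(2s)$, $\partial_z\bar a=1/(2s)$ we get
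\begin{equation}\label{second}
\begin{aligned}
Z&:=4v_{z\bar z}=2A+\tau^2P-\tau^2\cos\psi,\\
N&:=4v_{w\bar w}=2B+P=4q^{1/3}-q^{-2/3},\\
m&:=4v_{z\bar w}=\tau(2b-Pa\bar b),\\
n&:=-4v_{zw}=\tau(Pab+2a^2\bar b),\\
h&:=4v_{ww}=Pb^2+4a .
\end{aligned}
\end{equation}
Note that $\Delta v=Z+N$.

\smallskip
1. {\it The Hessian and $\tau$ determine the ray.} For $\tau>0$ we have
$n\bar m/\tau^2=4a^2\bar b^2-P^2b^2$ and $\cos\psi=\Re(a\bar b^2)$. Hence
\begin{equation}\label{inv}
\begin{aligned}
(4+P^2)\,h+Pn\bar m/\tau^2&=4(P^2+2P\cos\psi+4)\,a,\\
(2m+P\bar an)/\tau&=(4+P^2)\,b .
\end{aligned}
\end{equation}
The coefficients of $a$ and $b$ on the right are positive, and
$|a|=|b|=1$. Dividing the left sides by their moduli, we obtain first $a$
and then $b$ as smooth functions of $\tau$ and $D^2v$. For $\tau=0$ the
ray is determined by $a=h/4$.

\smallskip
2. {\it The Levi form.} Let $L_x(\xi,\eta)$ be the sum of the values of
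$D^2v(x)$ at $(\xi,\eta)$ and at $(i\xi,i\eta)$, that is,
$$L_x=Z|\xi|^2+2\Re(m\xi\bar\eta)+N|\eta|^2 .$$
For $\tau>0$ we write this as
\begin{equation}\label{levi}
L_x=\frac{|m\xi+4P\eta|^2}{4P}+S|\xi|^2+T|\eta|^2,
\end{equation}
where $S=Z-|m|^2/(4P)$ and $T=N-4P$. Since
$|m|^2=\tau^2(4+P^2-4P\cos\psi)$, the angle $\psi$ cancels from $S$:
$$S=2A+\tfrac34\tau^2P-\tau^2/P=\tfrac32q^{1/3}+\tfrac34q^{-2/3}-q^{2/3},
\qquad T=3q^{-2/3}.$$
Thus $N,S,T$ depend on $q$ alone, and for $q\ge1$
\begin{equation}\label{mono}
\frac{dN}{dq}>0,\qquad \frac{dT}{dq}<0,\qquad
\frac{dS}{dq}=\tfrac12q^{-2/3}-\tfrac12q^{-5/3}-\tfrac23q^{-1/3}<0 .
\end{equation}
By continuity, the inequality $L_x\ge S|\xi|^2+T|\eta|^2$ also holds at
$\tau=0$.

\smallskip
3. {\it Condition} (b). Suppose that $D^2v(x)\ge D^2v(y)$. Then
$L_x\ge L_y$. In particular $N(x)\ge N(y)$, so $\tau(x)\ge\tau(y)$. If
$\tau(x)>\tau(y)$, then at the vector $(\xi,\eta)=(4P(x),-m(x))$ formulas
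(\ref{levi}) and (\ref{mono}) give
$$L_x=S(x)|\xi|^2+T(x)|\eta|^2<S(y)|\xi|^2+T(y)|\eta|^2\le L_y,$$
a contradiction. Hence $\tau(x)=\tau(y)$.

The nonnegative Hermitian form $L_x-L_y$ now has a zero diagonal entry,
so $m(x)=m(y)$. Then $Z(x)=Z(y)$ as well, since $Z=S+|m|^2/(4P)$ for
$\tau>0$ and $Z=9/4$ for $\tau=0$. The nonnegative matrix
$D^2v(x)-D^2v(y)$ thus has zero trace, and so it vanishes. By step 1, $x$
and $y$ lie on the same ray.

\smallskip
4. {\it Condition} (a). Suppose that $D^2v_e(x)\ge0$, so that
$\partial_eL\ge0$ at $x$. We must show that $e\in\R x$.

Let $\tau(x)>0$. Evaluating $\partial_eL$ at $(0,1)$ gives $\tau_e\ge0$.
At the fixed vector $(4P(x),-m(x))$ the first term of (\ref{levi}) has
zero derivative at $x$, and (\ref{mono}) gives $\tau_e\le0$. So
$\tau_e=0$. As in step 3 we obtain in turn $N_e=0$, $m_e=0$, $Z_e=0$ and
$D^2v_e(x)=0$. Step 1 now gives $a_e=b_e=0$, hence $e\in\R x$.

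Let $\tau(x)=0$. By (\ref{second}), near $x$ we have
$$\Delta v=\mbox{const}+O(t^2),\qquad h=4a+O(t^2),\qquad
m=2\bar w/s+O(t^2).$$
By the first relation $D^2v_e(x)$ has zero trace, so it vanishes. The
other two then give $a_e=w_e=0$, and again $e\in\R x$. The lemma is
proved.

\medskip
We next define the torus-invariant function. From here on $P$ denotes a
fixed smooth positive function on $(0,\infty)$ such that
$$P=\tau^{2/3}\ \mbox{ for }\tau\le\tfrac12,\qquad
P=\tau^{-8/3}\ \mbox{ for }\tau\ge2 .$$
Let $G$ solve $G''-G'/\tau=P$ on $(0,\infty)$, and put $U=s^2G(\tau)$.
The solutions of the homogeneous equation are spanned by $1$ and
$\tau^2$. Hence there are quadratic forms $Q_0,Q_\infty$ such that
\begin{equation}\label{ends}
U=\begin{cases}
\frac9{16}s^{-2/3}t^{8/3}+Q_0&\mbox{for }\tau\le\frac12,\\[2pt]
\frac9{16}t^{-2/3}s^{8/3}+Q_\infty&\mbox{for }\tau\ge2 .
\end{cases}
\end{equation}
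So $U$ is even, of class $C^2$ in $\R^4\setminus\{0\}$, and smooth where
$0<\tau<\infty$.

\medskip
{\bf Lemma 3.} {\it The function $U$ satisfies {\rm (a)} on
$\{0<\tau<\infty\}$. If $x,y\in\S^3$ and $D^2U(x)-D^2U(y)$ is
semidefinite, then $\tau(x)=\tau(y)$. If in addition $0<\tau(x)<\infty$,
then $y=\pm x$.}

\medskip
{\em Proof.} Differentiating (\ref{hess}) gives
$$D^2U_e=\tau_e\,(A'|\xi|^2+B'|\eta|^2+P'\ell^2)+2P\,\ell\,\ell_e .$$
The linear form $\ell$ vanishes at $(iz,0)$ and $(0,iw)$. If
$\tau_e\ne0$, then by (\ref{AB}) the form $D^2U_e$ takes opposite signs
at these two vectors. If $\tau_e=0$ and $e\notin\R x$, then
$\ell_e\neq0$, and $\ell_e\perp\ell$ because the norm of $\ell$ is
$\sqrt{1+\tau^2}$. So $D^2U_e=2P\ell\,\ell_e$ is again indefinite.

Since $P>0$, the numbers $A$ and $B$ are the least eigenvalues of the
restrictions of $D^2U$ to the $\xi$-plane and the $\eta$-plane. With this
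meaning they extend continuously to $\tau\in[0,\infty]$. By (\ref{AB}),
$A$ is strictly decreasing and $B$ is strictly increasing. If
$D^2U(x)\ge D^2U(y)$, then $A(x)\ge A(y)$ and $B(x)\ge B(y)$, so
$\tau(x)=\tau(y)$. If this value lies in $(0,\infty)$, the difference of
the Hessians is $P(\ell(x)^2-\ell(y)^2)$. It has zero trace, so it
vanishes. Hence $\ell(y)=\pm\ell(x)$, that is, $y=\pm x$. The lemma is
proved.

\medskip
The last piece serves to separate $x$ from $-x$. Fix smooth functions
$f,g\ge0$ on $(0,\infty)$ with
$$(f,g)=(\tau^2,0)\ \mbox{ for }\tau\le\tfrac12,\qquad
(f,g)=(0,1)\ \mbox{ for }\tau\ge2,$$
such that $f=g$ only at $\tau=1$, where $f>0$ and $f'\ne g'$. Put
$$W=s^2\big(f(\tau)\cos\psi_1+g(\tau)\cos\psi_2\big),\qquad
\psi_1=2\theta-\varphi,\quad\psi_2=2\varphi-\theta .$$
Then $W=\Re(\bar zw^2)/|z|$ for $\tau\le\frac12$ and
$W=\Re(\bar wz^2)/|w|$ for $\tau\ge2$. So $W$ is smooth in
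$\R^4\setminus\{0\}$. It is odd and homogeneous of order 2.

\medskip
{\bf Lemma 4.} {\it If $0<\tau(x)<\infty$, then $M=D^2U_e(x)+D^2W(x)$ is
indefinite for every $e\in\R^4$.}

\medskip
{\em Proof.} Let $J(z,w)=(iz,-iw)$ and $R_\alpha=\cos\alpha+J\sin\alpha$.
The function $U$ is invariant under the rotations $R_\alpha$, so
$\nabla U(cR_\alpha x)=cR_\alpha\nabla U(x)$ for $c>0$. Thus $U_e$ is
linear on the plane spanned by $x$ and $Jx$, and the form $D^2U_e(x)$
vanishes on this plane.

The rotation $R_\alpha$ changes $\psi_1$ by $-3\alpha$ and $\psi_2$ by
$3\alpha$. Therefore
$$-9W(x)=\frac{d^2}{d\alpha^2}W(R_\alpha x)\Big|_{\alpha=0}
=\langle D^2W(x)Jx,Jx\rangle-2W(x).$$
Together with Euler's identities $D^2U_e(x)x=0$ and
$D^2W(x)x=\nabla W(x)$, this gives
$$Mx=\nabla W(x),\qquad \langle Mx,x\rangle=2W(x),\qquad
\langle MJx,Jx\rangle=-7W(x).$$

Suppose that $M$ is semidefinite. The last two equalities force $W(x)=0$.
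Then $\langle Mx,x\rangle=0$, and hence $\nabla W(x)=Mx=0$. In the local
coordinates $s,\tau,\psi_1,\psi_2$ these conditions read
$$f\sin\psi_1=g\sin\psi_2=0,\qquad
f\cos\psi_1+g\cos\psi_2=0,$$
$$f'\cos\psi_1+g'\cos\psi_2=0 .$$
The first line gives $fe^{i\psi_1}=-ge^{i\psi_2}$. So $f=g$, $\tau=1$ and
$\cos\psi_1=-\cos\psi_2=\pm1$. The second line then gives $f'(1)=g'(1)$,
contrary to the choice of $f$ and $g$. The lemma is proved.

\section{Proof of the Theorem}

By Lemmas 0 and 1 it suffices to construct one hyperbolic function. The
injectivity of the Hessian on $\S^3$ follows from (b).

Fix a smooth function $\chi(\tau)$ equal to 1 for $\tau\le\frac12$ and to
0 for $\tau\ge1$. For $\delta>0$ put
$$E_\delta(z,w)=\tfrac9{16}\,\chi(\tau)\,s^{-2/3}
\big((\delta^3s^2+t^2)^{4/3}-t^{8/3}\big),$$
$$U^\delta(z,w)=U(z,w)+E_\delta(z,w)+E_\delta(w,z),\qquad
u^\delta=U^\delta+\delta W .$$
The function $U^\delta$ is even. By (\ref{ends}),
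$$u^\delta(z,w)=\begin{cases}
\delta^4\,v(z,\delta^{-3/2}w)+Q_0&\mbox{for }\tau\le\frac12,\\[2pt]
\delta^4\,v(w,\delta^{-3/2}z)+Q_\infty&\mbox{for }\tau\ge2 .
\end{cases}$$
Hence $u^\delta$ is smooth in $\R^4\setminus\{0\}$. By Lemma 2, for every
$\delta>0$,
\begin{equation}\label{caps}
u^\delta\mbox{ is hyperbolic on each of the cones }
\{\tau\le\tfrac12\}\mbox{ and }\{\tau\ge2\}.
\end{equation}

As $\delta\to0$, both $U^\delta$ and $u^\delta$ tend to $U$ in $C^3$ on
compact subsets of $\{0<\tau<\infty\}$. They also tend to $U$ in $C^2$ on
compact subsets of $\R^4\setminus\{0\}$. Indeed, the function
$(\sigma^2+|w|^2)^{4/3}$ is $C^2$ on $\R\times\C$, and in $E_\delta$ we
substitute $\sigma=\delta^{3/2}s$ into it.

We claim that $u^\delta$ is hyperbolic for small $\delta$. On the compact
set $\S^3\cap\{\frac12\le\tau\le2\}$, condition (a) follows from Lemma 3
and the $C^3$ convergence. Elsewhere it follows from (\ref{caps}).

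Suppose that (b) fails along a sequence $\delta_k\to0$. Then there are
points $x_k\ne y_k$ of $\S^3$ for which
$$M_k=D^2u^{\delta_k}(x_k)-D^2u^{\delta_k}(y_k)$$
is semidefinite. We pass to subsequences freely, and assume that
$x_k\to x$ and $y_k\to y$. By the $C^2$ convergence, $D^2U(x)-D^2U(y)$ is
semidefinite. Lemma 3 leaves three possibilities.

\smallskip
1. Let $\tau(x)=\tau(y)\in\{0,\infty\}$. For large $k$ the points $x_k$
and $y_k$ lie in the same cone of (\ref{caps}). So $M_k$ is indefinite, a
contradiction.

\smallskip
2. Let $0<\tau(x)<\infty$ and $y=x$. By (\ref{diff}), the semidefinite
matrices $M_k/|x_k-y_k|$ tend to $D^2U_e(x)$ for some unit vector
$e\perp x$. This contradicts Lemma 3.

\smallskip
3. Let $0<\tau(x)<\infty$ and $y=-x$. Since $U^\delta$ is even and $W$ is
odd,
$$M_k=D^2U^{\delta_k}(x_k)-D^2U^{\delta_k}(-y_k)
+\delta_k\big(D^2W(x_k)+D^2W(-y_k)\big).$$
Here both $x_k$ and $-y_k$ tend to $x$. Put
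$\varepsilon_k=|x_k+y_k|+\delta_k$. We may assume that
$(x_k+y_k)/\varepsilon_k\to e$ and $\delta_k/\varepsilon_k\to\lambda\ge0$.
Then $e\perp x$ and $|e|+\lambda=1$. By (\ref{diff}),
$$M_k/\varepsilon_k\to D^2U_e(x)+2\lambda D^2W(x).$$
This limit is indefinite, by Lemma 3 if $\lambda=0$, and by Lemma 4
applied to $e/(2\lambda)$ if $\lambda>0$. This is again a contradiction.

\smallskip
Thus $u^\delta$ is hyperbolic for small $\delta$, and the theorem is
proved.

\medskip
{\bf Remark.} We indicate a step of [NV2] that fails, using the numbering
of the arXiv version. That proof considers the set $A_y$ of pairs of
distinct unit vectors $(\alpha,\beta)$ for which $u_{\alpha\beta}$ attains
its maximum at $y\in\S^3$. If $Q$ is the cubic Taylor form of $u$ at $y$,
then $Q_{\alpha\beta}=0$ for these pairs. In Case 4b a component of $A_y$
has dimension 3 and both its projections have dimension 2. Lemma 4 of
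[NV2] is invoked there to conclude that $Q$ depends on only two variables.

That lemma requires $Q_{\alpha\beta}=0$ for {\em all} pairs of distinct
points of a curve, and this does not follow from the dimension count.
For example, take $y=(0,0,0,1)$ and $Q=x_1x_2x_3$. Then
$Q_{\alpha\beta}=0$ on the set
$$\{(\alpha,\beta)\in\S^3\times\S^3:\ \alpha_3=\beta_3=0,\
\alpha_1\beta_2+\alpha_2\beta_1=0\},$$
which has dimension 3 and two-dimensional projections. Yet $Q$ is harmonic
and is not a function of two variables in any linear coordinates. Up to a
constant factor and a rotation, it is the cubic Taylor form of $v$ at each
point with $w=0$.

\bigskip
\centerline{REFERENCES}

\medskip\noindent
[A] A.D. Alexandroff, {\it Sur les th\'eor\`emes d'unicit\'e pour les
surfaces ferm\'ees}, Dokl. Akad. Nauk 22 (1939), 99--102.

\medskip\noindent
[CC] L. Caffarelli, X. Cabr\'e, {\it Fully Nonlinear Elliptic Equations},
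Amer. Math. Soc., Providence, R.I., 1995.

\medskip\noindent
[HNY] Q. Han, N. Nadirashvili, Y. Yuan, {\it Linearity of homogeneous
order-one solutions to elliptic equations in dimension three}, Comm. Pure
Appl. Math. 56 (2003), 425--432.

\medskip\noindent
[K] S. Kim, {\it Singular solutions for fully nonlinear elliptic PDE:
four dimensions suffice}, arXiv:2612.22467.

\medskip\noindent
[L] H.B. Lawson, Jr., {\it Complete minimal surfaces in $S^3$}, Ann.
Math. 92 (1970), 335--374.

\medskip\noindent
[NTV] N. Nadirashvili, V. Tkachev, S. Vl\u adu\c t, {\it Non-classical
solution to Hessian equation from Cartan isoparametric cubic},
arXiv:1111.0329.

\medskip\noindent
[NV1] N. Nadirashvili, S. Vl\u adu\c t, {\it Nonclassical solutions of
fully nonlinear elliptic equations}, Geom. Funct. Anal. 17 (2007),
1283--1296.

\medskip\noindent
[NV2] N. Nadirashvili, S. Vl\u adu\c t, {\it Homogeneous solutions of
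fully nonlinear elliptic equations in four dimensions}, Comm. Pure Appl.
Math. 66 (2013); arXiv:1201.1022.

\end{document}
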